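\documentclass[12pt]{amsart}
\usepackage{amscd,amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newtheorem{Pete}{Property}
\newtheorem*{Rqs}{Remarks}
\newtheorem*{Nots}{Notation}
\newtheorem*{Conv}{Convention}
\newtheorem*{CX}{The construction of $X$}
\newtheorem*{CG}{The construction of $\tilde G$}
\newtheorem*{CZ}{The construction of $Z$ and $Z'$}
\newcommand{\F}{\mathbb F_p}
\newcommand{\EM}{\mathrm K}
\newcommand{\Sy}{\mathfrak S}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}

\begin{document}
\title{A $3$-polyGEM with prescribed mod $p$ cohomology modulo nilpotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1961, N. Steenrod \cite{St} asked which algebras are the cohomology of a
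space. Modulo $p$ they must be unstable algebras, and J.F. Adams \cite{Ad} had
just shown that this is not sufficient. For polyGEMs, further restrictions were
found by Y. F\'elix, S. Halperin, J.-M. Lemaire and J.-C. Thomas \cite{FHLT}, by
J. Lannes and L. Schwartz \cite{LS} and by J. Grodal \cite{Gr}. In 2003, D. Jiang
\cite{Ji} constructed a $3$-polyGEM whose reduced mod $2$ cohomology is nonzero
and consists of nilpotent elements.

We show that no restriction survives modulo nilpotents. At every prime, every
connected unstable algebra of finite type is the quotient of the cohomology of a
$3$-polyGEM by an ideal of nilpotent elements. If it is finitely generated, it is
also the quotient, by a nilpotent ideal, of the cohomology of a group of finite
virtual cohomological dimension.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $p$ is a prime, $H^*X$ is cohomology with coefficients in $\F$, and
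$\mathcal K$ is the category of unstable algebras over the Steenrod algebra. The
letter $V$ denotes an elementary abelian $p$-group, and $H^*V=H^*BV$.

\begin{Conv}
A graded algebra is {\bf of finite type} if it is finite dimensional in each
degree. A space is of finite type if its mod $p$ cohomology is. Fibres, pullbacks
and pushouts of spaces are homotopical.
\end{Conv}

Steenrod's realization problem \cite{St} asks which unstable algebras are of the
form $H^*X$. The first obstruction is due to Adams:

\begin{Thm}\label{adams}
(Adams, \cite{Ad}) Let $p=2$ and $r\ge4$. If $u\in H^{2^r}X$ is killed by $Sq^i$
for $0<i<2^r$, then $u^2$ is a sum of Steenrod operations applied to classes of
degree strictly between $2^r$ and $2^{r+1}$. \hfill$\Box$
\end{Thm}

Much more is known today. K. Andersen and J. Grodal \cite{AG} determined the
realizable finitely generated polynomial algebras, and G. Gaudens and L. Schwartz
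\cite{GS} proved the non-realization conjecture of N. Kuhn. In general one has an
infinite sequence of obstructions \cite{Bl,BRS}.

Since the work of D. Quillen \cite{Qu}, cohomology rings have also been studied
modulo their nilpotent elements. D. Rector \cite{Re}, and then H.-W. Henn,
J. Lannes and L. Schwartz \cite{HLS}, classified unstable algebras from this point
of view. Their classification is algebraic, and does not say which algebras come
from spaces. The question has a finer form for the following class of spaces.

\begin{Def}
A {\bf $1$-polyGEM} is a product of Eilenberg--MacLane spaces $\EM(\pi,m)$,
$m\ge1$, with finitely many factors for each $m$. An {\bf $n$-polyGEM} is the
fibre of a map from an $(n-1)$-polyGEM to a $1$-polyGEM. In our constructions
$\pi$ will always be $\F$.
\end{Def}

Extending a theorem of J.-P. Serre, Lannes and Schwartz obtained:

\begin{Thm}\label{ls}
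(Lannes and Schwartz, \cite{LS}) Let $p=2$, and let $X$ be simply connected, of
finite type, with finitely many nonzero homotopy groups. If $\tilde H^*X\ne0$,
then it contains an element which is not nilpotent. \hfill$\Box$
\end{Thm}

A simply connected polyGEM of finite type with $\tilde H^*X\neq0$ has infinite
Lusternik--Schnirelmann category \cite{FHLT}, and its cohomology is not locally
finite over the Steenrod algebra \cite{Gr}. Grodal conjectured that Theorem
\ref{ls} holds for all polyGEMs. This is not so:

\begin{Thm}\label{jiang}
(Jiang, \cite{Ji}) At $p=2$ there are $3$-polyGEMs of finite type, of arbitrarily
high connectivity, whose reduced cohomology is nonzero and consists of nilpotent
elements. \hfill$\Box$
\end{Thm}

\begin{Def}
A morphism of unstable algebras is a {\bf thickening} if it is surjective and
every element of its kernel is nilpotent.
\end{Def}

The purpose of this article is to solve Steenrod's problem up to thickening, for
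spaces and for polyGEMs at the same time. We prove (Corollary \ref{main}):

\begin{quote}\em
For every prime $p$ and every connected unstable algebra $K$ of finite type,
there are a $3$-polyGEM $Y$ and a thickening $H^*Y\to K$.
\end{quote}

In particular, if $K$ has no nonzero nilpotent element, then
$H^*Y/\sqrt0\cong K$. This applies for instance to every unstable polynomial
algebra, and so to all the Dickson algebras. Taking $K=H^*S^n$ disproves Grodal's
conjecture at every prime. When $K$ is finitely generated we also prove a converse
to Quillen's theorems (Theorem \ref{noeth}): there is a thickening
$H^*\Gamma\to K$, where $\Gamma$ is a group with a subgroup of finite index having
a finite classifying space.

\begin{Rqs}
1. The thickening cannot be dispensed with, and cannot in general be split. For
$K=\mathbb F_2[x^{16}]\subset H^*(\mathbb Z/2)$, Theorem \ref{adams} shows that $K$
is not a retract in $\mathcal K$ of the cohomology of any space.

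2. By Theorem \ref{ls} one cannot ask that $Y$ have finitely many homotopy groups.
By \cite[\S4]{Ji}, stable $2$-polyGEMs do not suffice either. We do not claim that
$Y$ is an H-space, nor that the kernel has bounded exponent.

3. It is not hard to find a space which has the same morphisms to the algebras
$H^*V$ as $K$. The difficulty is to map its cohomology to $K$ itself, since higher
order operations may produce $p$-th roots which $K$ does not contain. We deal with
this by faithfully flat descent from the spaces of the spectrum $MU$, where
cochains are formal and the Frobenius map kills higher Tor groups. Descent from
even objects is inspired by \cite{HRW}. The device which compresses an infinite
tower into three stages is Jiang's.
\end{Rqs}

The article is organized as follows. Section 2 recalls results of Lannes, of
Ravenel and Wilson and of Munkholm, and draws two consequences from them. In
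Section 3 we realize $K$ by a space, and in Section 4 we replace this space by a
$3$-polyGEM. The last section treats finitely generated algebras.

\section{Preliminaries}

We begin with Lannes' theory. All the statements below can be found in the book
\cite{Sc}.

\begin{Thm}\label{lannes}
(Lannes, \cite{La}; see also \cite{LS,HLS})
\begin{enumerate}
\item If $Y$ is a connected nilpotent space whose homotopy groups are finite
$p$-groups, then $[BV,Y]\to\Hom_{\mathcal K}(H^*Y,H^*V)$ is bijective.
\item If $K\to L$ is an injective morphism of unstable algebras, every morphism
$K\to H^*V$ extends to $L$.
\item An element of an unstable algebra which is killed by all morphisms to all
the $H^*V$ is nilpotent.
\item An unstable submodule of $H^*V$ made of nilpotent elements is zero.
\hfill$\Box$
\end{enumerate}
\end{Thm}

Our Hopf algebras are connected, of finite type, commutative and cocommutative.
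We use the following facts from \cite{MM}.
\begin{itemize}
\item A Hopf algebra is a free module over any Hopf subalgebra.
\item A morphism is injective if it is injective on primitives. In general its
kernel is generated by the positive part of a Hopf subalgebra, which is dual to
the cokernel of the dual morphism.
\item A Hopf algebra without nonzero nilpotent elements is polynomial. The dual of
a primitively generated Hopf algebra is a tensor product of exterior algebras and
of algebras $\F[x]/(x^p)$.
\end{itemize}

\begin{Def}
An {\bf even algebra} is a polynomial algebra of finite type on generators of
positive even degrees. An {\bf even space} is a simply connected space whose
cohomology is an even algebra.
\end{Def}

\begin{Nots}
For $n\ge1$ let $W_n=\Omega^\infty\Sigma^{2n}MU$. Write
$MU_*=\mathbb Z[x_1,x_2,\dots]$ with $|x_i|=2i$, and put $x_0=p$. There are
infinite loop maps
$$W_n^\sharp=\prod_{i\ge0}W_{n+i}\xrightarrow{\ \sum x_i\ }W_n
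\xrightarrow{\ \theta\ }\EM(\F,2n),$$
where $\theta$ is the Thom map, and their composite is null. A {\bf Wilson space}
is a product $W$ of spaces $W_n$, each occurring finitely often. Taking products
gives $W^\sharp\to W\xrightarrow{\theta}\bar W$, and $W^\sharp$ is again a Wilson
space. We write $(\theta)\subset H^*W$ for the ideal generated by
$\theta^*\tilde H^*\bar W$.
\end{Nots}

Addition and multiplication in $MU$ induce two products, $*$ and $\circ$, on the
homology of the $W_n$. They satisfy
\begin{equation}\label{distr}
(a*a')\circ c=\sum(a\circ c')*(a'\circ c''),\qquad \Delta c=\sum c'\otimes c''.
\end{equation}
Let $b_i\in H_{2i}W_1$ be the image of the standard generator of
$H_{2i}\mathbb{CP}^\infty$ under the complex orientation.

\begin{Thm}\label{rw}
(Wilson, \cite{Wi}; Ravenel and Wilson, \cite{RW}) The space $W_n$ is even, and
its integral homology is free and lies in even degrees. Under $*$, the algebra
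$H_*W_n$ is generated by the classes $x_*(b_{i_1}\circ\dots\circ b_{i_r})$, where
$r\geq n$, the $i_\nu$ are positive, and $x\in MU_{2(r-n)}$ is viewed as a map
$W_r\to W_n$. \hfill$\Box$
\end{Thm}

The next statement is implicit in the theory of Hopf rings. We include a proof.

\begin{Prop}\label{kernel}
For a Wilson space $W$, the kernel of $H^*W\to H^*W^\sharp$ is $(\theta)$. Hence
$H^*W/(\theta)$ is an even algebra, and $H^*W^\sharp$ is free over it.
\end{Prop}

\begin{proof}
The second sentence follows from the first and from the facts recalled on Hopf
algebras. For the first we may take $W=W_n$. Let $Q_n$ be the quotient of $H_*W_n$
by the ideal generated by the image of $\tilde H_*W_n^\sharp$. By duality it is
enough to show that $\theta_*:Q_n\to H_*\EM(\F,2n)$ is injective.

By (\ref{distr}), the product $\circ$ passes to the quotients $Q_n$. The formal
group law of $MU$ is additive modulo $(x_1,x_2,\dots)$, so
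$H_*\mathbb{CP}^\infty\to Q_1$ is a ring homomorphism. Its source is a divided
power algebra. Therefore, in $Q_1$ and for $i>0$, we have $b_i^{*p}=0$, and $b_i$
is decomposable unless $i$ is a power of $p$. Theorem \ref{rw} and (\ref{distr})
now show that $Q_n$ is generated by the classes
$$b_J=b_{p^{j_1}}\circ\dots\circ b_{p^{j_n}},\qquad 0\le j_1\le\dots\le j_n.$$
Formula (\ref{distr}) also gives $a^{*p}\circ c=(a\circ vc)^{*p}$, where $v$ is the
Verschiebung. Since $v$ commutes with $\circ$ and $vb_{pi}=b_i$, we get
$b_J^{*p}=0$. So $Q_n$ is a quotient of the algebra $\F[b_J]/(b_J^p)$.

Let $t_1,\dots,t_n$ generate $H^*((\mathbb{CP}^\infty)^n)$. For a Steenrod
operation $\mathcal P$, the value of $\mathcal P\iota_{2n}$ on $\theta_*b_J$ is the
coefficient of $t_1^{p^{j_1}}\cdots t_n^{p^{j_n}}$ in $\mathcal P(t_1\cdots t_n)$.
The monomial symmetric function with these exponents is
$\mathcal P(t_1\cdots t_n)$ for a suitable Milnor basis element $\mathcal P$. As the
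classes $\mathcal P\iota_{2n}$ are primitive, the $\theta_*b_J$ are linearly
independent modulo decomposables. Finally $H^*\EM(\F,2n)$ is primitively
generated. By the structure of its dual, $\F[b_J]/(b_J^p)$ injects into
$H_*\EM(\F,2n)$, and hence so does $Q_n$.
\end{proof}

\begin{Lem}\label{powers}
Let $S$ be a space of finite type, and $m:S^p\to S'$ a map whose homotopy class is
invariant under cyclic permutation. Then the restriction of $m$ to the diagonal
sends $H^*S'$ into the $p$-th powers of $H^*S$.
\end{Lem}

\begin{proof}
The invariants in $(H^*S)^{\otimes p}$ are spanned by the elements $a^{\otimes p}$
and by the sums over free orbits. Multiplication kills the latter.
\end{proof}

We turn to formality. Let $C^*S$ be the $E_\infty$-algebra of mod $p$ cochains on
$S$. A graded commutative algebra is regarded as an $E_\infty$-algebra with zero
differential. The following lemma is a form of a theorem of H.J. Munkholm
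\cite{Mu}. For part (1) see also G. Horel \cite{Ho}.

\begin{Lem}\label{formal}
\begin{enumerate}
\item If $S$ is an even space, there is an equivalence of $E_2$-algebras
$H^*S\to C^*S$ inducing the identity.
\item Let $B$ be an even algebra and $C$ an $E_2$-algebra over $\F$ with cohomology
of finite type. Two $E_2$-maps $B\to C$ which agree on cohomology are homotopic as
$E_1$-maps.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) For $|y|$ even, $\F[y]$ is obtained from the free $E_2$-algebra on $y$ by
attaching cells of even dimension \cite[3.11]{ABM}. (Over $\F$ the even integer
$|y|$ plays no role, as one may regrade by the weight.) Since $H^*S$ vanishes in
odd degrees, every generator $y_i$ of $H^*S$ defines an $E_2$-map
$\F[y_i]\to C^*S$. We multiply these maps, using that $C^*S$ is an
$E_\infty$-algebra.

(2) Put $B_n=\F[y_1,\dots,y_n]$. The multiplication $C^{\otimes n}\to C$ of an
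$E_2$-algebra is an $E_1$-map, natural for $E_2$-maps. Moreover the composite
$\bigotimes\F[y_i]\to B_n^{\otimes n}\to B_n$ is the identity. So an $E_2$-map
$B_n\to C$ is, as an $E_1$-map, the product of its restrictions to the $\F[y_i]$.
These are free $E_1$-algebras, so the restrictions are determined by cohomology.
This proves the claim for each $B_n$. Now $B_n$ is a finite cell $E_1$-algebra,
namely the cobar construction on an exterior coalgebra. The fundamental groups of
$\Map_{E_1}(B_n,C)$ are therefore finite, and there is no $\lim^1$ term on passing
to $B$.
\end{proof}

\begin{Def}
Let $T$ be a connected space of finite type and $W$ an even space. A map $T\to W$
is {\bf regular} if the image $A$ of $H^*W$ in $H^*T$ is a polynomial algebra, and
$H^*T$ is a free $A$-module.
\end{Def}

\begin{Prop}\label{frob}
Consider maps $T\to W\to M\leftarrow N$, where $W$, $M$, $N$ are even and $T\to W$
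is regular.
\begin{enumerate}
\item The map $H^*T\otimes_{H^*M}H^*N\to H^*(T\times_MN)$ is injective.
\item Let $\varphi:M\to M'$ be a map of even spaces such that $\varphi^*$ takes its
values in $p$-th powers. Then the image of
$$H^*(T\times_{M'}N)\to H^*(T\times_MN)$$
is contained in $H^*T\otimes_{H^*M}H^*N$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $B=H^*M$, $B'=H^*M'$ and $D=H^*N$, and let $A$ be the image of $H^*W$ in
$H^*T$. Choose the equivalences of Lemma \ref{formal}(1) for $W$, $M$, $M'$ and
$N$. An algebra section $A\to H^*W$ gives an $E_2$-map $A\to C^*T$. By Lemma
\ref{formal}(2), the three squares
$$\begin{CD}
B@>>>A@.\qquad B@>>>D@.\qquad B'@>>>B\\
@VVV@VVV@VVV@VVV@VVV@VVV\\
C^*M@>>>C^*T@.\qquad C^*M@>>>C^*N@.\qquad C^*M'@>>>C^*M
\end{CD}$$
commute up to homotopy of $E_1$-maps. A basis of $H^*T$ over $A$ gives an
equivalence of right $A$-modules $H^*T\simeq C^*T$. Thus the algebra map
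$C^*M'\to C^*M$, the right module $C^*T$ and the left module $C^*N$ are
simultaneously equivalent to their cohomology.

By the Eilenberg--Moore theorem, $C^*(T\times_MN)$ is the derived tensor product
$C^*T\otimes_{C^*M}C^*N$, and likewise for $M'$. The map in (2) is therefore
identified with the algebraic map
$$\bigoplus_{s\ge0}\Tor^{B'}_s(H^*T,D)\to\bigoplus_{s\ge0}\Tor^B_s(H^*T,D),$$
compatibly with the maps from $H^*T\otimes D$ to $\Tor_0$. This proves (1).

For an even algebra $E$, let $E^p$ be its subalgebra of $p$-th powers. The map
$B'\to B$ factors through $B^p$, and $H^*T$ is free over $A$. So (2) follows if
$\Tor_s^{B^p}(A,D)\to\Tor_s^B(A,D)$ is zero for $s>0$.

Let $\mathcal B=\{A\otimes B^{\otimes s}\otimes D\}_s$ be the bar construction. It
is a simplicial commutative ring with homotopy groups $\Tor^B_*(A,D)$. The
Frobenius map identifies it with its subring
$\mathcal B^p=\{A^p\otimes(B^p)^{\otimes s}\otimes D^p\}_s$. This map is zero on
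$\pi_s$ for $s>0$ (cf. \cite[11.6]{BS}): it factors through the diagonal
$\mathcal B\to\mathcal B^{\wedge p}$, and the diagonal $S^s\to S^{ps}$ is null.
Hence $\pi_s\mathcal B^p\to\pi_s\mathcal B$ is zero. Finally, $A\otimes D$ is free
over $A^p\otimes D^p$, so
$$\Tor_s^{B^p}(A,D)=(A\otimes D)\otimes_{A^p\otimes D^p}\pi_s\mathcal B^p.$$
The map to $\Tor_s^B(A,D)$ is $A\otimes D$-linear, and the assertion follows.
\end{proof}

\section{The construction of the realization}

This section is devoted to the central result:

\begin{Thm}\label{space}
Let $K$ be a connected unstable algebra of finite type. There are a connected
space $X$ of finite type and a thickening $\rho:H^*X\to K$. If $K^i=0$ for
$0<i\le c$, then $X$ can be taken $c$-connected.
\end{Thm}

The first subsection defines $X$ and three auxiliary spaces. The second computes
what we need of their cohomology. The third constructs $\rho$ by descent and
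examines its kernel.

\subsection{The construction of the spaces}

\begin{CX}
A homogeneous basis of the positive part of $K$ gives a product $G$ of spaces
$\EM(\F,m)$ and a surjection $\pi:R=H^*G\to K$. Let $I$ be its kernel. Let
$(z_\alpha)$ be a homogeneous basis of $I$ if $p=2$, and of the even part of $I$ if
$p$ is odd. Let $F$ be the fibre of the map
$$(z_\alpha^{p^2}):G\to\prod_\alpha\EM(\F,p^2|z_\alpha|).$$
We define $X$ as the pushout of the two projections
$$F\xleftarrow{\ pr_1\ }F\times_GF\xrightarrow{\ pr_2\ }F,$$
that is, as the fibrewise join of $F$ with itself over $G$. It is connected and of
finite type. If $K^i=0$ for $0<i\le c$, then $G$ and the fibre of $X\to G$ are
$c$-connected, and so is $X$.
\end{CX}

\begin{CG}
By Serre and Cartan, $R$ is a polynomial algebra on classes $e_\gamma$, tensored
with an exterior algebra if $p$ is odd. The $e_\gamma$ are Steenrod operations on
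the fundamental classes. Their powers $e_\gamma^p$ have even degrees $2m_\gamma$,
and are also Steenrod operations on the fundamental classes. They thus define an
infinite loop map $G\to\bar W$, where $W=\prod_\gamma W_{m_\gamma}$. We put
$$\tilde G=G\times_{\bar W}W,\qquad\tilde R=H^*\tilde G.$$
This is a connected infinite loop space of finite type.

The subalgebra $R'=\F[e_\gamma^p]$ of $R$ is spanned by the $p$-th powers of
homogeneous elements, so it is stable under the Steenrod algebra. It is therefore
the image of $H^*\bar W$. Note that $R$ is free over $R'$.
\end{CG}

\begin{CZ}
Write $p|z_\alpha|=2n_\alpha$. As $z_\alpha^p\in R'$, some class in
$H^{2n_\alpha}W$ has the same image in $\tilde R$ as $z_\alpha^p$. This class lifts
to $MU^{2n_\alpha}(W)$, since the integral homology of $W$ is free and even. We
obtain maps
$$\tilde G\to W\to M=\prod_\alpha W_{n_\alpha}$$
under which the Thom class $\theta_\alpha$ of the factor $W_{n_\alpha}$ pulls back
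to the image of $z_\alpha^p$. Let $M'=\prod_\alpha W_{pn_\alpha}$, and let
$\varphi:M\to M'$ be the $p$-th power in $MU$-cohomology on each factor. We put
$$Z=\tilde G\times_MM^\sharp,\qquad Z'=\tilde G\times_{M'}M^\sharp.$$
The Thom classes of $M'$ pull back to the $\theta_\alpha^p$ on $M$. They thus give
the images of the $z_\alpha^{p^2}$ on $\tilde G$, and zero on $M^\sharp$. So the
$z_\alpha^{p^2}$ vanish on $Z'$, and we can choose a lifting $Z'\to F$:
\begin{equation}\label{diag}
\begin{CD}
Z@>>>Z'@>>>F\\
@VVV@VVV@VVV\\
\tilde G@=\tilde G@>>>G.
\end{CD}
\end{equation}
\end{CZ}

\subsection{The properties of the construction}

\begin{Pete}\label{P1}
The $R$-module $\tilde R$ is free, and
$H^*(\tilde G\times_G\tilde G)=\tilde R\otimes_R\tilde R$. The maps
$\tilde G\to W$ and $\tilde G\times_G\tilde G\to W\times W$ are regular.
\end{Pete}

\begin{proof}
In $H^*V$, every $p$-th power is a polynomial in first Chern classes, and so comes
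from $MU$. Hence every map $BV\to G$ lifts to $\tilde G$. The primitives of $R$ are
sums of Steenrod operations on the fundamental classes, and it is classical that
they are detected by maps $BV\to G$ (see \cite[Ch.~1]{Sc}). So the morphism of Hopf
algebras $R\to\tilde R$ is injective, and $\tilde R$ is free over $R$. The formula
for $H^*(\tilde G\times_G\tilde G)$ follows from the Eilenberg--Moore spectral
sequence, which converges because $\pi_1G$ is a finite $p$-group \cite{Dw}.

By Proposition \ref{kernel}, $H^*W/(\theta)$ is a polynomial algebra. Lift its
generators to $H^*W$, and call $w_\delta$ their images in $\tilde R$. The image $A$
of $H^*W$ in $\tilde R$ is generated by $R'$ and the $w_\delta$. Let
$D\subset\tilde R$ be the Hopf subalgebra generated by $R$ and $A$, and let $R^+$
be the augmentation ideal of $R$.

Since $W^\sharp\to\bar W$ is null, the map $W^\sharp\to W$ lifts to $\tilde G$ with
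constant projection to $G$. This gives morphisms
$$H^*W/(\theta)\to D/R^+D\to H^*W^\sharp.$$
The first is surjective, and the composite is injective by Proposition
\ref{kernel}. So the first is an isomorphism. As $D$ is free over $R$, the
monomials in the $w_\delta$ form a basis of it. In other words
$$D=R\otimes\F[w_\delta],\qquad A=R'\otimes\F[w_\delta].$$
Now $\tilde R$ is free over $D$, and $D$ is free over the polynomial algebra $A$.
So $\tilde G\to W$ is regular. In the same way $\tilde R\otimes_R\tilde R$ is free
over $D\otimes_RD=R\otimes\F[w_\delta]^{\otimes2}$. The latter is free over
$R'\otimes\F[w_\delta]^{\otimes2}$, which is the image of $H^*(W\times W)$.
\end{proof}

Let $I_1\subset R$ be the ideal generated by all Steenrod operations on the
$z_\alpha^p$. It is contained in $I$. We put
$$K_1=R/I_1,\qquad L=\tilde R\otimes_{H^*M}H^*M^\sharp.$$

\begin{Pete}\label{P2}
The algebra $L$ is a free $K_1$-module with a basis containing $1$. Consequently
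$K_1\subset L$, and
$$K_1=\{\ell\in L\mid\ell\otimes1=1\otimes\ell\text{ in }L\otimes_RL\}.$$
\end{Pete}

\begin{proof}
By Proposition \ref{kernel}, $H^*M^\sharp$ is free over $H^*M/(\theta)$. Hence $L$
is free over
$$\tilde R\otimes_{H^*M}H^*M/(\theta)=\tilde R/I_1\tilde R=\tilde R\otimes_RK_1,$$
which is free over $K_1$ by Property \ref{P1}. The algebras being connected, we may
take $1$ as a basis element. The formula follows by writing $\ell$ in this basis.
\end{proof}

\begin{Pete}\label{P3}
The maps $L\to H^*Z$ and $L\otimes_RL\to H^*(Z\times_GZ)$ are injective. The image
of $H^*F\to H^*Z$ is contained in $L$.
\end{Pete}

\begin{proof}
We have
$$Z\times_GZ=(\tilde G\times_G\tilde G)\times_{M\times M}(M^\sharp\times M^\sharp),$$
$$L\otimes_RL=(\tilde R\otimes_R\tilde R)\otimes_{H^*(M\times M)}
H^*(M^\sharp\times M^\sharp).$$
So both injectivity statements follow from Property \ref{P1} and Proposition
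\ref{frob}(1). By Lemma \ref{powers} and the commutativity of $MU$, the map
$\varphi^*$ takes its values in $p$-th powers. By Proposition \ref{frob}(2), the
image of $H^*Z'$ in $H^*Z$ lies in $L$. Finally $Z\to F$ factors through $Z'$.
\end{proof}

\subsection{The cohomology of $X$}

Consider the unstable $R$-algebra
$$E=\{u\in H^*F\mid pr_1^*u=pr_2^*u\text{ in }H^*(F\times_GF)\}.$$
The Mayer--Vietoris sequence of $X$ gives a surjection from $H^*X$ to the algebra
of pairs $(u_1,u_2)$ such that $pr_1^*u_1=pr_2^*u_2$, and the kernel has square
zero. Restriction to the diagonal $F\to F\times_GF$ shows that $u_1=u_2$. So
$H^*X\to E$ is a thickening, and it remains to construct a thickening $E\to K$.

Let $u\in E$. By Property \ref{P3}, its image $\ell$ in $H^*Z$ belongs to $L$.
Diagram (\ref{diag}) gives a map $Z\times_GZ\to F\times_GF$, so
$\ell\otimes1$ and $1\otimes\ell$ have the same image in $H^*(Z\times_GZ)$. By
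Properties \ref{P3} and \ref{P2}, $\ell$ lies in $K_1$. Since $K_1$ is an unstable
subalgebra of $H^*Z$, we obtain a morphism of unstable $R$-algebras
$$\rho:E\to K_1\to K.$$
It is surjective because $R\to K$ is.

Suppose that $\rho(u)=0$. By Theorem \ref{lannes}(1) and (3), $u$ is nilpotent
provided that $g^*u=0$ for every map $g:BV\to F$. Let $f:BV\to G$ be the projection
of $g$. The classes $f^*z_\alpha$ are nilpotent, so all the elements of $f^*I$ are.
By Theorem \ref{lannes}(4) we have $f^*I=0$. Hence $f^*=\phi\pi$ for a morphism
$\phi:K\to H^*V$.

By Theorem \ref{lannes}(2), the composite $K_1\to K\to H^*V$ extends to $H^*Z$.
Restricting this extension to $H^*F$ and applying Theorem \ref{lannes}(1), we get a
map $g_0:BV\to F$. Its projection to $G$ is homotopic to $f$, and
$g_0^*u=\phi\rho(u)=0$. The maps $g$ and $g_0$ together define a map
$BV\to F\times_GF$. As $u\in E$, it follows that $g^*u=g_0^*u=0$. This completes
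the proof of Theorem \ref{space}. \hfill$\Box$

\section{The $3$-polyGEMs}

We now show that, up to thickening, every space can be replaced by a $3$-polyGEM.
The construction adapts that of \cite[\S3]{Ji}. Lannes' theory takes the place of
the computations with Hopf algebras made there, so that no H-space structure is
needed.

\begin{Thm}\label{poly}
Let $X$ be a connected space of finite type. There are a connected $3$-polyGEM $Y$,
whose homotopy groups are finite $p$-groups, and a map $X\to Y$ which induces a
thickening $H^*Y\to H^*X$. If $X$ is $c$-connected, so is $Y$.
\end{Thm}

For $n$ even, let $E_n$ be the fibre of $\iota_n^p:\EM(\F,n)\to\EM(\F,pn)$. At
$p=2$ these are the spaces of Milgram used in \cite{Ji}. The map
$E_n\to\EM(\F,n)$ is a principal fibration with group $\EM(\F,pn-1)$.

\begin{Lem}\label{free}
The group $H^{pn-1}V$ acts freely on $[BV,E_n]$.
\end{Lem}

\begin{proof}
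The stabilizer of a class lying over $f\in H^nV$ is the image of
$$\pi_1(\Map(BV,\EM(\F,n)),f)\to\pi_1\Map(BV,\EM(\F,pn))=H^{pn-1}V.$$
An element of the source is a class $f+\epsilon a\in H^n(S^1\times BV)$, where
$\epsilon$ generates $H^1S^1$. Its image is zero, since $(f+\epsilon a)^p=f^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
We construct maps $X\to Y_j\to P_j$ by induction on $j$. Let $Y_0=P_0$ be the
product of spaces $\EM(\F,m)$ given by a basis of $\tilde H^*X$. For $j\ge1$, let
$z_1,\dots,z_r$ be a basis of the kernel of $H^jP_{j-1}\to H^jX$. The squares
$z_i^2$ define a map
$$\kappa_j:P_{j-1}\to G_j=\EM(\F,2j)^r,$$
and we put
$$P_j=P_{j-1}\times E_{2j}^r,\qquad Y_j=Y_{j-1}\times_{G_j}E_{2j}^r.$$
Then $Y_j\to Y_{j-1}$ is the principal fibration classified by the $z_i^{2p}$.
These classes vanish on $X$, so we can lift $X\to Y_{j-1}$ to $Y_j$.

By induction, $Y_j$ is the fibre of the map $P_j\to G_1\times\dots\times G_j$ whose
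$i$-th component is the difference between $\kappa_i$ and the canonical map from
the $i$-th factor $E_{2i}^r$. Let $P$ and $Y$ be the homotopy limits of the $P_j$
and the $Y_j$. The space $P$ is a $2$-polyGEM, and $Y$ is the fibre of a map
$P\to\prod_jG_j$. So $Y$ is a $3$-polyGEM. Both towers stabilize in each degree, so
$P$ and $Y$ are nilpotent spaces whose homotopy groups are finite $p$-groups, and
$H^*Y$ is the colimit of the $H^*Y_j$. If $X$ is $c$-connected, then $r=0$ for
$j\le c$, and $Y$ is $c$-connected.

Let $\rho:H^*Y\to H^*X$ be the induced morphism. It is surjective, and so is its
restriction to $H^*P$. Let $J$ be the kernel of this restriction. We make two
observations.
\begin{itemize}
\item The image of $J$ in $H^*Y$ consists of nilpotent elements. Indeed
$H^jP=H^jP_{j-1}$, so $J$ is spanned in degree $j$ by the $z_i$, and $z_i^{2p}$
vanishes on $Y_j$.
\item Two maps $BV\to Y$ which are homotopic in $P$ induce the same morphism on
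$H^*Y$. Indeed, the fibres of $[BV,Y_j]\to[BV,Y_{j-1}]$ are the orbits of
$(H^{2pj-1}V)^r$. The map $[BV,Y_j]\to[BV,E_{2j}^r]$ is equivariant, and the action
on its target is free by Lemma \ref{free}. By induction, $[BV,Y_j]\to[BV,P_j]$ is
injective for all $j$.
\end{itemize}

Let $g:BV\to Y$ be any map. By the first observation and Theorem \ref{lannes}(4),
$g^*$ kills the image of $J$. So there is a morphism $\phi:H^*X\to H^*V$ such that
$g^*$ and $\phi\rho$ agree on $H^*P$. By Theorem \ref{lannes}(1), $\phi\rho$ is
induced by a map $g':BV\to Y$, and $g$, $g'$ are homotopic in $P$. The second
observation gives $g^*=\phi\rho$. Thus the kernel of $\rho$ is killed by every
$g^*$, and consists of nilpotent elements by Theorem \ref{lannes}(1) and (3).
\end{proof}

A composite of thickenings is a thickening. Theorems \ref{space} and \ref{poly}
therefore give the result announced in the introduction.

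\begin{Cor}\label{main}
Let $K$ be a connected unstable algebra of finite type, with $K^i=0$ for
$0<i\le c$. There are a $c$-connected $3$-polyGEM $Y$, whose homotopy groups are
finite $p$-groups, and a thickening $H^*Y\to K$. If $K$ has no nonzero nilpotent
element, then $H^*Y/\sqrt0\cong K$. \hfill$\Box$
\end{Cor}

\section{The finitely generated algebras}

Let $\Gamma$ be a group with a subgroup of finite index having a finite classifying
space. Quillen \cite{Qu} showed that $H^*\Gamma$ is a finitely generated algebra.
We prove that, up to thickening, there is no other constraint.

\begin{Thm}\label{noeth}
Let $K$ be a connected, finitely generated unstable algebra. There are a symmetric
group $\Sy$, a connected finite $\Sy$-CW complex $U$ and a surjection of unstable
algebras $H^*_\Sy U\to K$ whose kernel is a nilpotent ideal. Moreover
$H^*_\Sy U\cong H^*\Gamma$ for a group $\Gamma$ as above.
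\end{Thm}

Call a morphism $f:K\to H^*V$ {\bf finite} if it makes $H^*V$ a finitely generated
$K$-module. If $N$ is an unstable $K$-module, $T_V(N;f)$ denotes the component at
$f$ of Lannes' functor $T_VN$. The functor $T_V$ is exact and commutes with tensor
products \cite{La}. We use three further results.

\begin{itemize}
\item (Rector \cite{Re}, Broto and Zarati \cite{BZ}) If $f$ is finite, the rank of
$V$ is at most the Krull dimension $d$ of $K$. Let $\bar K$ be the limit of the
$H^*V$ over the pairs $(V,f)$ with $f$ finite. The kernel of $K\to\bar K$ consists
of nilpotent elements, and every element of $\bar K$ has a $p^i$-th power in the
image for some $i$.

\item (Henn \cite[\S1]{He}) For $f$ finite, the functor sending $N$ to the dual of
$T_V(N;f)^n$ is represented by a finitely generated unstable $K$-module $I_f(n)$.
Every finitely generated unstable $K$-module embeds in a finite sum of such
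modules.

\item (Lannes, see \cite{He}) For a finite group $\Sy$ and a finite $\Sy$-CW
complex $U$, the algebra $T_VH^*_\Sy U$ is naturally the product of the
$H^*_{C(\tau)}(U^{\tau(V)})$. Here $\tau$ runs over the conjugacy classes of
homomorphisms $V\to\Sy$, and $C(\tau)$ is the centralizer of $\tau(V)$.
\end{itemize}

By Henn's theorem there is an exact sequence $0\to K\to I^0\to I^1$, where $I^0$
and $I^1$ are finite sums of modules $I_f(n)$. We fix $m\ge1$ greater than all the
integers $n$ which occur.

\begin{Lem}\label{retract}
Let $K\to K'$ be a morphism of unstable algebras such that
$T_V(K;f)\to T_V(K';f)$ is bijective in degrees $<m$ for every finite $f$. Then it
has a retraction in $\mathcal K$.
\end{Lem}

\begin{proof}
By the choice of $m$, a morphism of unstable $K$-modules $K\to K$ extends uniquely
to $K'$. Let $r:K'\to K$ extend the identity. The morphism $K\to K'\otimes_KK'$
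satisfies the same hypothesis. The two maps $a\otimes b\mapsto r(ab)$ and
$a\otimes b\mapsto r(a)r(b)$ both extend the identity, so they are equal.
\end{proof}

\begin{Lem}\label{sym}
There are a symmetric group $\Sy=\Sy_{p^e}$, with $e\ge d$, and a morphism
$\sigma:H^*\Sy\to K$ with the following property. For every finite
$f:K\to H^*V$, the composite $f\sigma$ is the restriction along a free action of
$V$ on $p^e$ points.
\end{Lem}

\begin{proof}
A group $V$ of rank at most $d$ has a free action on $p^d$ points, unique up to
conjugacy, and its subgroups act freely too. Restriction along these actions
defines $\sigma_0:H^*\Sy_{p^d}\to\bar K$. The nilradical of $K$ is nilpotent, so
for $i$ large the unstable subalgebra $K^{(i)}$ spanned by the $p^i$-th powers
injects into $\bar K$. As $H^*\Sy_{p^d}$ is finitely generated, for $j$ large
$\sigma_0$ sends all $p^j$-th powers into $K^{(i)}$. By Lemma \ref{powers}, applied
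$j$ times, restriction along the diagonal embedding $\Sy_{p^d}\to\Sy_{p^{d+j}}$
takes its values in $p^j$-th powers. We take $e=d+j$, and let $\sigma$ be the
resulting morphism to $K^{(i)}\subset K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noeth}]
Let $\pi:H^*G\to K$ be as in Section 3. With $\sigma$ it gives a surjection
$\pi_1:R_1=H^*(B\Sy\times G)\to K$. Consider the $\Sy$-space
$\mathcal G=\Map(E\Sy,G)$. An equivariant map $U\to\mathcal G$ amounts to a map
$E\Sy\times_\Sy U\to G$, and $\mathcal G^V\simeq\Map(BV,G)$ for $V\subset\Sy$.

Let $\mathcal V$ be the family of elementary abelian $p$-subgroups of $\Sy$ which
act freely on the $p^e$ points. For $V\in\mathcal V$, let
$\mathcal G(V)\subset\mathcal G^V$ be the union of the components corresponding to
the morphisms $f\pi$ with $f$ finite. It has finitely many components, and their
homotopy groups are finite. The subspaces $\mathcal G(V)$ are preserved by
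conjugation and by restriction to subgroups.

We build a finite $\Sy$-complex $U\to\mathcal G$, with isotropy groups in
$\mathcal V$, such that for each $V\in\mathcal V$ the image of $U^V$ lies in
$\mathcal G(V)$ and the map $U^V\to\mathcal G(V)$ is $m$-connected. Starting from
the empty complex, we treat the conjugacy classes in $\mathcal V$ by decreasing
rank. Suppose that $U^V\to\mathcal G(V)$ is $(i-1)$-connected. By the finiteness
just noted, finitely many $i$-cells make it $i$-connected. We attach the
corresponding equivariant cells $\Sy/V\times D^i$. The additional $i$-cells which
this puts in $U^V$ do not affect $i$-connectedness, and the fixed points of the
subgroups already treated do not change. Taking $V=0$ shows that $U$ is connected.

Put $H=H^*_\Sy U$, an unstable $R_1$-algebra. Let $f:K\to H^*V$ be finite, and view
$V$ as a member of $\mathcal V$ by means of a free action. Let $C$ be its
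centralizer. By Lemma \ref{sym} and Lannes' formula, the morphism
\begin{equation}\label{comp}
T_V(R_1;f\pi_1)\to T_V(H;f\pi_1)
\end{equation}
is the map induced in $C$-equivariant cohomology by the part of
$U^V\to\mathcal G(V)$ which lies over the component $f\pi$. It is therefore
bijective in degrees $<m$. Since $T_V$ is exact and commutes with tensor products,
$K\to H\otimes_{R_1}K$ satisfies the hypothesis of Lemma \ref{retract}. A
retraction gives a morphism of unstable $R_1$-algebras $\rho:H\to K$, which is
surjective.

By Quillen \cite{Qu}, $H$ is finitely generated, and an element of $H$ is nilpotent
if it is killed by the morphisms $\phi:H\to H^*V$ given by the points of $U^V$,
$V\in\mathcal V$. Such a point lies over a component $f\pi$ with $f$ finite. Then
$\phi$ and $f\rho$ both restrict to $f\pi_1$ on $R_1$. By (\ref{comp}) we have
$T_V(H;f\pi_1)^0=\F$, so there is only one such morphism and $\phi=f\rho$. Hence
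the kernel of $\rho$ consists of nilpotent elements. Being finitely generated, it
is a nilpotent ideal.

Finally, replace $U$ by an equivariantly homotopy equivalent finite simplicial
complex. The functorial Kan--Thurston theorem of I. Leary \cite[Theorem A]{Le}
gives a finite aspherical $\Sy$-complex $U'$ and an equivariant homology
isomorphism $U'\to U$. The group $\Gamma=\pi_1(E\Sy\times_\Sy U')$ contains
$\pi_1U'$ with finite index, and $H^*\Gamma=H^*_\Sy U'\cong H$.
\end{proof}

\end{document}
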